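# Isoperimetry and the threshold 1/2 for site percolation on plane triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every plane triangulation of minimum degree at least 6 has site percolation threshold $p_c\le 1/2$, as conjectured by Angel, Benjamini and Horesh. We prove that every nonamenable plane triangulation has $p_c<1/2$, as conjectured by Benjamini and Schramm. Neither result needs symmetry or bounded degrees. We also disprove the conjecture of Benjamini and Schramm that superlogarithmic isoperimetry forces $p_c\le1/2$, with counterexamples of isoperimetric dimension arbitrarily close to 2.

## 1. Introduction

A *plane triangulation* is an infinite simple graph $G$, with vertex set $V$, drawn in $\mathbb R^2$ so that every compact set meets finitely many edges and every face is a bounded triangle. Let $p_c$ be its critical probability for Bernoulli site percolation. For $A\subset V$, let $\partial A$ be the set of vertices outside $A$ with a neighbour in $A$. With infima over finite nonempty sets, put
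$$h(G)=\inf\frac{|\partial A|}{|A|},\qquad \operatorname{Dim}(G)=\sup\Big\{d:\ \inf\frac{|\partial A|}{|A|^{(d-1)/d}}>0\Big\}.$$
The graph is *nonamenable* if $h(G)>0$.

For bounded degree plane triangulations, Benjamini and Schramm [BS1] conjectured that:

- $p_c\le1/2$ if $\operatorname{Dim}(G)\ge2$;
- more generally, $p_c\le1/2$ if $|\partial A|\ge f(|A|)\log|A|$ for some $f\to\infty$ (see also [B] and [GP, §11]);
- $p_c<1/2$ if $h(G)>0$.

Angel, Benjamini and Horesh [ABH] singled out the question whether $p_c\le1/2$ when all degrees are at least 6.

**Previous results.** The best bounds I know of are these.

- In any graph, $p_c\le 1/(1+h(G))$ [BS1]. This is below $1/2$ only when $h(G)>1$. The strict inequality for the regular hyperbolic triangulations is in [BS2].
- Under the weak isoperimetric hypothesis, Georgakopoulos and Panagiotis [GP] proved the bound $1/2$ for *bond* percolation. For site percolation their bound is $1-1/(\Delta-1)$, where $\Delta$ is the maximum degree.
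- Peled [P] bounded $p_c$ by a universal constant close to 1 for transient triangulations of bounded degree.
- Haslegrave and Panagiotis [HP] proved $p_c\le2/3$ for minimum degree 6, and $p_c<1/2$ for minimum degree 7.

**New results.** Fix a vertex $o$.

**Theorem 1.** For every $h>0$ there is $\varepsilon>0$ with the following property. If a plane triangulation satisfies $|\partial A|\ge h|A|$ for all but finitely many finite connected sets $A\ni o$, then $p_c\le 1/2-\varepsilon$.

**Corollary.** Every plane triangulation with $\operatorname{Dim}(G)>2$ has $p_c<1/2$.

**Theorem 2.** Every plane triangulation of minimum degree at least 6 has $p_c\le1/2$.

**Theorem 3.** For every $d<2$ there is a bounded degree plane triangulation with $\operatorname{Dim}(G)\ge d$ and $p_c>1/2$. For every $p<1$ there is one with $\operatorname{Dim}(G)>1$ and $p_c\ge p$.

The triangular lattice shows that Theorem 2 is sharp. Theorem 3 disproves the second Benjamini–Schramm assertion, and Theorem 1 proves the third. The first assertion remains open only when $\operatorname{Dim}(G)$ is exactly 2; I do not settle that case beyond Theorem 2.

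**Method.** The starting point is the idea by which Federici and Georgakopoulos [FG] relate nonamenability to hyperbolicity. In a plane graph without accumulation points, a cycle is both a cutset and a loop filled by the faces inside it. Expansion can therefore be exchanged for an inequality between area and length.

We use this exchange directly for the Corollary and Theorem 3. For Theorems 1 and 2 we apply it to random monochromatic boundaries. Colour symmetry forces such a boundary to enclose a large area, isoperimetry turns the area into many disjoint escape routes, and the argument repeats. The resulting clusters have tails heavy enough to pay for sprinkling in a version of the exploration argument of [BS1].

## 2. Planar preliminaries

We identify vertex sets with the subgraphs they induce. Let $H$ be a connected one-ended subgraph of $G$, and let $A$ be finite and connected in $H$. Write $\partial_HA$ for its boundary in $H$, $D_H(A)$ for the infinite component of $H\setminus A$, and
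$$\Gamma_H(A)=\partial_HA\cap D_H(A).$$
We omit the subscript when the ambient graph is clear.

**Contours.** The *contour* $\nabla A$ is the set of edges of $G$ between $A$ and $D_G(A)$. It is a minimal cut, so its edges have a cyclic order in which consecutive edges share a face. Their outer endpoints form a closed walk around $A$. Hence $\Gamma_G(A)$ contains a cycle surrounding $A$.

**Domains and fans.** A *domain* is the infinite component of $G\setminus K$, where $K$ is finite, connected and nonempty. A domain is one-ended, and its complement is finite and connected.

A *fan* of $A$ in $H$ is a family of disjoint rays (one-way infinite paths) in $H\setminus A$, each meeting $\partial_HA$ exactly in its first vertex. By Menger's theorem, the largest size of a fan is
$$N_H(A)=\min\{|\partial_HU|:\ U\supset A\text{ finite and connected in }H\}.\tag{1}$$

**Sectors.** Let $H$ be a domain and take a fan of $A$ of size $N$. Attach each ray by an edge to a spanning tree $T$ of $A$. The resulting tree cuts the plane into $N$ unbounded *gaps*, each between two cyclically consecutive rays. The connected set $V\setminus H$ lies in one gap. Number the rays $\rho_1,\dots,\rho_N$ cyclically so that this gap is between $\rho_N$ and $\rho_1$.

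For an interval $I\subset\{1,\dots,N\}$, the *sector* $H_I$ consists of $T$, the rays indexed by $I$ with their attaching edges, and all vertices and edges in the gaps between $\rho_i$ and $\rho_{i+1}$ for $i,i+1\in I$. Sectors have the following properties.

- $H_I$ is a connected subgraph of $H$, increasing in $I$. Sectors of disjoint intervals share only the vertices of $A$.
- $\partial_{H_I}A=\partial_HA\cap H_I$.
- $H_I$ is one-ended. Indeed, a cycle surrounding a large finite set meets $H_I$ in arcs that end on the rays, and it crosses every gap.
- Every face inside a cycle of $H_I$ has its edges in $H_I$. Indeed, the omitted gaps and rays are unbounded connected sets disjoint from the cycle.

**Lemma 1.** Let $H$ be a domain or a sector, and let $A$ be finite and connected in $H$.

(a) $\Gamma(A)$ is connected in $H$.

(b) Colour $H\setminus A$ black and white. Let $B$ and $W$ be the unions of the black and of the white components meeting $\partial A$. Exactly one of the following holds:

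- $W$ is finite and $\Gamma(A\cup W)\subset B$; we call $\Gamma(A\cup W)$ the *black ring*;
- $B$ is finite and $\Gamma(A\cup B)\subset W$; we call $\Gamma(A\cup B)$ the *white ring*;
- both $B$ and $W$ are infinite.

The first case holds if and only if $W$ is finite and $\Gamma(A\cup W)$ meets $\partial A$.

*Proof.* (a) We use Timár's parity argument [T]. Suppose that $\Gamma(A)$ splits into nonempty sets $\Gamma_1,\Gamma_2$ with no edge of $H$ between them. Let $E_1$ be the set of edges of $H$ from $A$ to $\Gamma_1$. Every triangle of $H$ contains an even number of edges of $E_1$. Since $A$ and $D(A)$ are connected, some cycle $Z$ of $H$ contains exactly one.

If $H$ is a sector, or a domain whose complement is outside $Z$, then $Z$ is the sum modulo 2 of the faces inside it. These are triangles of $H$, a contradiction. Otherwise, take a cycle $Z'$ surrounding $A\cup(V\setminus H)$. Then $Z+Z'$ is a sum of triangles of $H$, and $Z'$ avoids $E_1$. This is again a contradiction.

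(b) If $W$ is finite, then $\Gamma(A\cup W)$ is black and, by (a), connected. Suppose that $B$ meets $D(A\cup W)$. A black path from $\partial A$ to a common vertex lies entirely in $D(A\cup W)$, so it starts in $\Gamma(A\cup W)$. Hence there is a black ring. This proves the last assertion, and it settles the case where exactly one of $B,W$ is infinite.

If both are finite, take a ray starting in $A$, and let $v$ be its last vertex in $A\cup B\cup W$. Then $v\notin A$; say $v\in B$. We have $v\in D(A\cup W)$, so there is a black ring. The successor of $v$ lies in $\Gamma(A\cup B)\setminus W$, so there is no white ring. ∎

## 3. Three probabilistic estimates

Give the vertices independent uniform labels in $[0,1]$. A vertex is *$p$-open* if its label is at most $p$. It is *black* if it is $\frac12$-open, and *white* otherwise.

In this section $H$ is a domain and $A\subset H$ is finite and connected. Let $B_p(A)$ be the union of the $p$-open components of $H\setminus A$ that meet $\partial_HA$. This set does not depend on the labels in $A$.

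**Lemma 2.** For each $\delta\in(0,1)$ there is a nonincreasing function $y_\delta(N)\to0$, independent of $G$, $H$ and $A$, with the following property.

Open vertices independently, with probability at least $\delta$ on $\partial A$ and at least $1/2$ on the rest of $H\setminus A$. Let $B$ be the union of the open components meeting $\partial A$. Call a ray *missed* if $B$ is finite and disjoint from it. Then in any fan of size $N$, the expected fraction of missed rays is at most $y_\delta(N)$.

*Proof.* By monotonicity we may take the probabilities to be exactly $\delta$ and $1/2$. For an interval $I$, let $Y_I$ be the fraction of the rays indexed by $I$ that are missed when $B$ is computed in $H_I$.

We first show that
$$\mathbb P(Y_I=0)\ge\delta/2.\tag{2}$$
Apply Lemma 1(b) in $H_I$ to $A'=A\cup\partial_{H_I}A$, with open and closed as the colours. A ring meets every ray of the sector, because these rays start in $A'$. So there is always a monochromatic connected set in $H_I\setminus A'$, adjacent to $A'$, that is infinite or meets all these rays. By symmetry, an open such set exists with probability at least $1/2$. It is adjacent to a vertex of $\partial_{H_I}A$, which is independently open with probability $\delta$. This proves (2).

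Fix $m\ge2$, and let $z_k$ be the supremum of $\mathbb EY_I$ over all sectors with $m^k$ rays. Split an interval $I$ of length $m^{k+1}$ into $m$ equal intervals, and let $\bar Y$ be the average of their variables $Y$. These variables are independent, and $Y_I\le\bar Y\,\mathbf 1_{\{Y_I>0\}}$. Therefore
$$\mathbb EY_I\le(1-\delta/2)\,\mathbb E\bar Y+\mathbb E|\bar Y-\mathbb E\bar Y|\le(1-\delta/2)z_k+m^{-1/2}.$$
Iterate this bound. Then split the whole fan into intervals of length $m^k$ and a remainder. The expected fraction of missed rays is at most
$$(1-\delta/2)^k+\frac{2}{\delta\sqrt m}+\frac{m^k}{N}.$$
Let $y_\delta(N)$ be the infimum of this expression over $m$ and $k$. ∎

**Lemma 3.** If $A$ has a fan of size $N$, then for every $m>0$,
$$\mathbb P\big(|B_{1/2}(A)|\le mN\big)\le 2\cdot9^m\sqrt{y_{1/2}(N)}.$$

*Proof.* Write $B=B_{1/2}(A)$. Fix a ray $\rho$ of the fan and condition on the colours off $\rho$. Let $B'$ be the set reached from $\partial A$ by black paths avoiding $A\cup\rho$. If $B'$ is infinite, so is $B$.

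Otherwise, let $Z$ be the number of vertices of $\rho$ adjacent to $A\cup B'$. The conditional probability that $\rho$ is missed is $2^{-Z}$. Each black vertex among these $Z$ lies in $B$. Markov's inequality for $3^{-|B\cap\rho|}$ therefore bounds the conditional probability that $|B\cap\rho|\le2m$ by $9^m(2/3)^Z\le9^m2^{-Z/2}$. By Jensen's inequality,
$$\mathbb P(B\text{ finite},\ |B\cap\rho|\le2m)\le9^m\,\mathbb P(\rho\text{ missed})^{1/2}.$$
If $|B|\le mN$, the event on the left holds for at least half the rays. Average over the rays and apply Lemma 2. ∎

A *weight* is a function $w$ from vertices to nonnegative integers. Put $w(X)=\sum_{v\in X}w(v)$ for finite $X$, and $w(X)=\infty$ for every infinite $X$.

**Lemma 4.** Let $p\ge1/2$. Let $A_*\ni x$ be finite and connected in $H$, with $w(A_*)\ge1$. Suppose that every finite connected $A\supset A_*$ in $H$ satisfies
$$\mathbb P\big(w(B_p(A))\ge10^4w(A)\big)\ge0.9.\tag{3}$$
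Then for $n=10^{4j}$ with $j\ge1$,
$$\mathbb P\big(w(B_p(\{x\}))\ge n\big)\ge2^{-|A_*|}n^{-1/4}.$$

*Proof.* We show by induction on $j$ that, for all such $A$,
$$\mathbb P\big(w(B_p(A))\ge10^{4j}w(A)\big)\ge10^{-j}.\tag{4}$$
The lemma follows by taking $A=A_*$ and requiring $A_*\setminus\{x\}$ to be $p$-open.

The case $j=1$ follows from (3). If no finite set has weight at least $10^4w(A)$, then (3) says that $B_p(A)$ is infinite with probability at least $0.9$, and (4) holds. Assume otherwise.

Define sets $A=A^0\subset A^1\subset\cdots$ by applying Lemma 1(b) to $A^i$. If both $B$ and $W$ are infinite, stop. If there is a black ring, call it $\Gamma^{i+1}$ and put
$$A^{i+1}=\Gamma^{i+1}\cup\big(H\setminus D(A^i\cup W)\big).$$
Treat a white ring symmetrically. The set $A^{i+1}$ is finite, connected and contains $\partial A^i$. Every edge of $H$ leaving it starts in $\Gamma^{i+1}$.

By the last assertion of Lemma 1, the event that a step produces a given set $A'$ with a given ring colour depends only on the colours in $A'\setminus A^i$. Reversing those colours reverses the ring colour and preserves $A'$. Hence, given the sequence of sets, the ring colours are independent and fair.

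Let $\tau$ be the first $i\ge1$ for which $A^i$ is undefined or $w(A^i)\ge10^4w(A)$. It is finite, because an infinite sequence $(A^i)$ exhausts $H$. Let $\mathcal E$ be the event that

1. those of $\Gamma^{\tau-1}$ and $\Gamma^\tau$ that are defined are black, and
2. if $\tau\ge2$, a $p$-open path in $A^{\tau-1}\setminus A$ joins $\partial A$ to $\Gamma^{\tau-1}$.

The first condition has probability at least $1/4$. The second holds on the event in (3), since then $B_p(A)\not\subset A^{\tau-1}$. Thus $\mathbb P(\mathcal E)\ge0.15$.

On $\mathcal E$ we have $B_p(A^{\tau-1})\subset B_p(A)$, because black rings are connected and $p$-open. If $A^\tau$ is undefined, $B_p(A)$ is therefore infinite. Otherwise $\Gamma^\tau\subset B_p(A)$, and so $B_p(A^\tau)\subset B_p(A)$. The event $\mathcal E\cap\{A^\tau=A'\}$ depends only on labels in $A'$, so it is independent of $B_p(A')$. The induction hypothesis for $A'$ now gives (4). ∎

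## 4. An exploration

The next lemma finds a boundary vertex from which the unexplored graph still expands.

**Lemma 5.** Let $S\subset V$ be finite and connected, and put $K=S\cup\partial S$. Let $\rho_1,\dots,\rho_N$ be a nonempty fan of $S$ in $G$, with first vertices $x_1,\dots,x_N$. Let $H_i$ be the infinite component of $G\setminus(K\setminus\{x_i\})$, a domain containing $x_i$. Suppose that a weight $w$ satisfies
$$w(U)\le L\,(N+|\partial U\setminus K|)\tag{5}$$
for all finite connected $U\supset S$. Then for some $i$, every finite connected $A\ni x_i$ in $H_i$ satisfies $N_{H_i}(A)\ge w(A)/(4L)$.

*Proof.* Otherwise, by (1), for each $i$ there is a finite connected $A_i\ni x_i$ in $H_i$ with $w(A_i)>4L|\partial_{H_i}A_i|$.

Number the rays cyclically, and let $I_i\ni i$ index the rays that $A_i$ meets. Since $A_i$ is connected and avoids $S$, planarity shows that $I_i$ is a cyclic interval. Each of these rays has a last exit from $A_i$, so $|\partial_{H_i}A_i|\ge|I_i|$. If $A_i$ meets $A_j$, then $I_i\cup I_j$ is also a cyclic interval.

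As in Vitali's covering lemma, choose disjoint sets $A_i$ greedily, in decreasing order of $|I_i|$. Every index is within distance $|I_i|$ of some chosen $I_i$. Hence the sum $\sigma$ of $|\partial_{H_i}A_i|$ over the chosen sets is at least $N/3$. The union $U$ of $S$ and the chosen sets is connected, and
$$w(U)>4L\sigma\ge L(N+\sigma)\ge L(N+|\partial U\setminus K|).$$
This contradicts (5). ∎

**The process.** Fix $p<p'$ and a finite connected seed $S\ni o$. Let $S_0$ consist of $S$ and the $p$-open components of $G\setminus S$ adjacent to it.

Given a finite $S_t$, put $K_t=S_t\cup\partial S_t$ and $N_t=N_G(S_t)$. Choose an untested vertex $x$ that starts a ray in a fan of $S_t$. Let $H$ be the infinite component of $G\setminus(K_t\setminus\{x\})$. *Test* whether $x$ is $p'$-open.

- If it is, reveal $B_p(\{x\})$ in $H$ and put $S_{t+1}=S_t\cup\{x\}\cup B_p(\{x\})$.
- If it is not, put $S_{t+1}=S_t$.

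Apart from the tests, we only ever reveal whether a vertex is $p$-open. Given the history, the labels outside $K_t$ are uniform on $[0,1]$, those of untested vertices of $\partial S_t$ are uniform on $(p,1]$, and all these labels are independent. In particular, each test succeeds with probability at least $p'-p$.

At time $t$ there is a fan of at least $N_t-t$ rays starting at untested vertices. If $\bigcup_tS_t$ is infinite with positive probability, then $p_c\le p'$.

We shall use the following consequence of the strong law of large numbers.

**(LLN)** Suppose each step yields a nonnegative gain, which is at least $n$ with conditional probability at least $\pi$. Let $\lambda<n\pi$. Then the probability that the process reaches some time $t\ge t_0$ with total gain less than $\lambda t$ is at most a function of $n,\pi,\lambda,t_0$ that tends to 0 as $t_0\to\infty$.

## 5. Proof of Theorem 1 and the Corollary

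Assume $h\le1$. Let $n$ be a large power of $10^4$, to be chosen depending only on $h$. Put
$$\varepsilon=n^{-2/3},\qquad p=\tfrac12-2\varepsilon,\qquad p'=\tfrac12-\varepsilon.$$
Take $S$ so large that $|\partial U|\ge h|U|$ for all finite connected $U\supset S$. Run the process as long as $S_t$ is finite and
$$\text{(i) } |S_t|\ge2t/h,\qquad\text{(ii) } |\partial S_t|\le2|S_t|.$$

**Choosing $x$.** By (1) and (i), there is a fan of size $N\ge h|S_t|/2$ starting at untested vertices. For finite connected $U\supset S_t$, condition (ii) gives
$$h|U|\le|\partial S_t|+|\partial U\setminus K_t|\le4N/h+|\partial U\setminus K_t|.$$
So Lemma 5 applies with $w\equiv1$ and $L=4/h^2$. Let $x$ be the vertex it provides. Then $N_H(A)\ge a|A|$ for all finite connected $A\ni x$ in $H$, where $a=h^2/16$.

**The gain.** Apply Lemma 3 with $m=10^4/a$. There is $k=k(h)$ such that (3) holds at parameter $1/2$ whenever $A\ni x$ and $|A|\ge k$. Lemma 4 then gives
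$$\mathbb P\big(|B_{1/2}(\{x\})|\ge n\big)\ge2^{-k}n^{-1/4}.$$

To pass from $1/2$ to $p$, reveal this set one vertex at a time, stopping once $n$ open vertices are found. At parameter $1/2$, the probability of finding $n$ open vertices before $n-n^{3/5}$ closed ones is $O(e^{-n^{1/5}/4})$, by Hoeffding's inequality. For every other outcome with $n$ open vertices, the ratio of its probabilities at $p$ and at $1/2$ is at least
$$(1-4\varepsilon)^n(1+4\varepsilon)^{n-n^{3/5}}=(1-16\varepsilon^2)^n(1+4\varepsilon)^{-n^{3/5}},$$
which tends to 1. So for large $n$,
$$\mathbb P\big(|B_p(\{x\})|\ge n\big)\ge2^{-k-1}n^{-1/4}.$$
Thus $|S_{t+1}\setminus S_t|\ge n$ with conditional probability at least $\pi=\varepsilon2^{-k-1}n^{-1/4}$. Since $n\pi=2^{-k-1}n^{1/12}$, we can fix $n$ so that $n\pi>2/h$ and $p>1/3$.

**Survival.** If (i) fails at time $t$, then $t>h|S|/2$ and the total gain is less than $2t/h$. By (LLN), this has probability tending to 0 as $|S|\to\infty$.

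For (ii), list the vertices outside $S$ in the order in which they are first examined. They are independently $p$-open with probability $p>1/3$. With probability tending to 1 as $|S|\to\infty$, the number found closed never exceeds $2|S|$ plus twice the number found open. Those found open lie in $S_t\setminus S$, and every vertex of $\partial S_t$ has been found closed. So on this event (ii) never fails.

For large $S$, therefore, with positive probability either some $S_t$ is infinite or (i) holds for all $t$. Hence $p_c\le1/2-\varepsilon$. ∎

*Proof of the Corollary.* We follow the exchange between expansion and filling in [FG]. If $\operatorname{Dim}(G)>2$, a cycle of length $\ell$ encloses $o(\ell^2)$ vertices, and hence $o(\ell^2)$ faces by Euler's formula. Splitting closed walks into cycles gives the same filling bound for them.

Gromov's gap theorem (see [Bo]) states that if closed walks of length $\ell$ in a simply connected simplicial complex can be filled with $o(\ell^2)$ triangles, then they can be filled with $O(\ell)$ triangles. In the plane, any filling of a cycle uses every face inside it. Applying this to a cycle in $\Gamma(A)$ surrounding a finite connected set $A$ gives $|A|=O(|\partial A|)$. So Theorem 1 applies. ∎

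## 6. Proof of Theorem 2

Let all degrees be at least 6, and fix $1/2<p_1<p<p'<1$. We show that $p_c\le p'$. In this section *closed* means not $p_1$-open.

The plan is to count only area near vertices of degree at least 7. This area satisfies a linear isoperimetric inequality. Away from such vertices, closed clusters are subcritical.

### 6.1 Flat vertices

We use two facts from [ABH]. First, a triangulated disc with $\ell$ boundary vertices and internal degrees at least 6 has at most $(\ell+3)^2/12$ vertices. Hence
$$|A|\le C|\Gamma(A)|^2\quad\text{for finite connected }A.\tag{6}$$
Second, $G$ with unit equilateral faces is CAT(0). So if all vertices within distance $2R$ of $v$ have degree 6, the ball of radius $R$ about $v$ is isomorphic to a ball in the triangular lattice.

On the triangular lattice, connection probabilities decay exponentially at density $1-p_1<1/2$ [K]. Choose $R$ so that there, given that the origin is closed, the expected number of vertices at distance $R$ joined to it by a closed path is less than 1. Call $v$ *flat* if all vertices within distance $2R$ of $v$ have degree 6. Let $F$ be the set of flat vertices.

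Explore a closed cluster inside any subset of $F$ one $R$-ball at a time, restarting from each vertex reached at distance $R$. The restarting points are dominated by a subcritical branching process with bounded offspring; this is Hammersley's classical comparison. Hence the cluster size is dominated by a fixed random variable $\xi$ with a finite exponential moment.

Let $\kappa(v)$ be the number of edges at $v$ having a non-flat endpoint.

**Lemma 6.** There is $L_0\ge1$ such that $\kappa(U)\le L_0|\partial U|$ for all finite $U$. Consequently $\kappa(A)\le L_0N_G(A)$ for finite connected $A$.

*Proof.* This is an Euler count of the kind used in [ABH]. Let $e$ be the number of edges between $U$ and $\partial U$. By planarity, at most $3(|U|+|\partial U|)$ edges meet $U$. Therefore
$$\sum_{v\in U}(\deg v-6)+e\le6|\partial U|.$$
Let $U^*$ consist of the vertices of $U$ that have degree at least 7 or a neighbour outside $U$. The display gives $\sum_{v\in U^*}\deg v\le42|\partial U|$.

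A vertex $v\in U\setminus U^*$ with $\kappa(v)>0$ is joined to a vertex of $U^*$ by a path of length at most $2R+1$ whose other vertices have degree 6. There are at most $42\cdot6^{2R+1}|\partial U|$ such vertices $v$, and each has $\kappa(v)\le6$. This proves the first assertion. The second follows from (1). ∎

Given $F'\subset F$, call an edge *$F'$-exceptional* if it has an endpoint outside $F'$.

**Lemma 7.** There is $\beta\in(0,1)$ such that the following holds with probability tending to 1 as $m\to\infty$, uniformly in $F'\subset F$ and $x\in V$.

Let $E$ be any finite union of contours $\nabla A$, where each $A$ is a finite connected set containing $x$, with $|\nabla A|\ge m$ and with all of $\partial A\cap F'$ closed. Then at least $\beta|E|$ edges of $E$ are $F'$-exceptional.

*Proof.* Call two edges adjacent if they share a face. Independently *retain* each exceptional edge with a small probability $\gamma$. Call an edge *active* if it is retained, or if it is non-exceptional and has a closed endpoint.

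Explore the active component of a given edge $e$ as follows. To process an edge, reveal the closed clusters in $F'$ of the four vertices on its two faces. Suppose that $X$ new closed vertices are found. Examine for retention all unexamined edges on those two faces or on a face at one of the $X$ vertices. There are at most $5+18X$ of them. Process $e$ first, and then every retained edge found.

Closed vertices of $F'$ on a common face lie in the same cluster. It follows, by induction along a path of active edges, that every edge of the active component is examined.

Given the past, $X$ is dominated by a sum of four independent copies of $\xi$. For small $\gamma$, the exploration is thus dominated by a subcritical branching process with exponential moments. So the active component has at least $s$ edges with probability at most $Ce^{-cs}$.

Call a connected set of $s$ edges *bad* if at most $\beta s$ of them are exceptional and all the others have a closed endpoint. Given the labels, a bad set is entirely active with probability at least $\gamma^{\beta s}$. For small $\beta$, the probability that $e$ lies in a bad set of size $s$ is therefore at most
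$$\gamma^{-\beta s}Ce^{-cs}\le Ce^{-cs/2}.$$

If $E$ violates the conclusion, then some component of $E$ is bad. This component contains one of the contours, so its size $s$ is at least $m$. By (6), it contains one of the first $Cs^2$ edges of a fixed geodesic ray from $x$. The probability of this is $O\big(\sum_{s\ge m}s^2e^{-cs/2}\big)$. ∎

### 6.2 Running the exploration

Put $E_t=\bigcup_{s\le t}\nabla S_s$. Run the process of Section 4 as long as $S_t$ is finite and

(i) $N_t\ge2t$;

(ii) at least $\beta|E_t|$ edges of $E_t$ are $F$-exceptional.

By (6), we can make $N_G(S)$ as large as we wish by enlarging the seed, and always $N_t\ge N_G(S)$. None of the constants below depends on $S$ or $t$.

Every edge of $E_t$ meets $S_t$. So (ii) and Lemma 6 give
$$\Big|\bigcup_{s\le t}\Gamma(S_s)\Big|\le|E_t|\le\kappa(S_t)/\beta\le L_0N_t/\beta.\tag{7}$$

Put $F_t=F\setminus K_t$. For $v\in D(S_t)$, let $w_t(v)$ be the number of $F_t$-exceptional edges at $v$. Put $w_t=0$ elsewhere. An edge counted by $w_t(v)$ but not by $\kappa(v)$ has a flat endpoint in $\Gamma(S_t)$. Flat vertices have degree 6, so for finite $U$,
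$$w_t(U)\le\kappa(U)+12|\Gamma(S_t)|.\tag{8}$$

Define the gain of step $t$ to be $g_t=w_t(S_{t+1}\setminus S_t)$. The sets $S_{s+1}\setminus S_s$ are disjoint. So whenever (ii) holds, the same count and (7) give
$$\sum_{s<t}g_s\le\kappa(S_t)+12|E_t|\le L_1N_t,\qquad L_1=L_0(1+12/\beta).\tag{9}$$

**Choosing $x$.** By (i), there is a fan of size at least $N_t/2$ starting at untested vertices. For finite connected $U\supset S_t$, the boundary of $U\cup(V\setminus D(S_t))$ lies in $\Gamma(S_t)\cup(\partial U\setminus K_t)$. Lemma 6 and (8) give
$$w_t(U)\le(L_0+12)|\Gamma(S_t)|+L_0|\partial U\setminus K_t|.$$
By (7), this implies (5) with $L=2L_0(L_0+12)/\beta$. Let $x$ be the vertex provided by Lemma 5, and put $a=1/(4L)$. Then
$$N_H(A)\ge a\,w_t(A)\quad\text{for all finite connected }A\ni x\text{ in }H.\tag{10}$$

**Verifying (3).** Fix an integer $J$ with $a\beta J/2\ge10^4+1$, and put $\delta=(p-p_1)/J$. We claim that there is a constant $k\ge1$ such that (3) holds for the weight $w_t$ whenever $A\ni x$ and $w_t(A)\ge k$.

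Put $N=\lceil a\,w_t(A)\rceil$ and, working in $H$, define
$$A_j=A\cup B_{p_1+j\delta}(A),\qquad 0\le j\le J.$$
If some $A_j$ is infinite, the event in (3) holds.

Condition on $A_0,\dots,A_{j-1}$, with $A_{j-1}$ finite. By (10), $A_{j-1}$ has a fan of size $N$ in $H$. The vertices of $H\setminus A_{j-1}$ are independently $(p_1+j\delta)$-open, with probability at least $\delta$ on $\partial_HA_{j-1}$ and at least $1/2$ elsewhere. By Lemma 2, except with probability $2y_\delta(N)$, the set $A_j$ is infinite or meets at least $N/2$ rays of this fan.

If $A_j$ is finite, the last edge by which such a ray leaves $A_j$ lies in $\nabla A_j$. Both endpoints of that edge are outside $A_{j-1}$, so it lies in no earlier contour. Thus, except with probability $2Jy_\delta(N)$, either $A_J$ is infinite or
$$\Big|\bigcup_{j\le J}\nabla A_j\Big|\ge JN/2.$$

Each $\nabla A_j$ has at least $N$ edges. The set $\partial_GA_j\cap F_t$ lies in $\partial_HA_j$, so it is closed. Given the history of the exploration, the labels on $F_t$ are independent and uniform. We may therefore apply Lemma 7 with $F'=F_t$ and $m=N$. Every edge of these contours meets $A_J$. So, with probability tending to 1 uniformly as $N\to\infty$,
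$$w_t(A_J)\ge\beta JN/2\ge(10^4+1)\,w_t(A).$$
Since $N\ge ak$, this proves the claim.

**The gain.** Take the seed so large that $N_G(S)\ge k$. The contour $\nabla(V\setminus H)$ has at least $N_t\ge k$ edges, all of them $F_t$-exceptional, and one of them ends at $x$. Take $k$ consecutive edges of this contour, including that one. Their endpoints in $H$ form a connected set $A_*\ni x$ with $|A_*|\le k\le w_t(A_*)$.

By Lemma 4, for $n$ a positive power of $10^4$, we have $g_t\ge n$ with conditional probability at least
$$\pi=(p'-p)2^{-k}n^{-1/4}.$$
Fix $n$ with $n\pi>2L_1$.

**Survival.** Every vertex of $\partial S_t$ is closed, and $|\nabla S_t|\ge N_G(S)$. By Lemma 7 with $F'=F$ and the vertex $o$, the probability that (ii) ever fails tends to 0 as $N_G(S)\to\infty$.

If (ii) holds at time $t$ but (i) fails, then $t>N_G(S)/2$, and by (9) the total gain is less than $2L_1t$. By (LLN), this also has probability tending to 0.

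So for a large seed, $\bigcup_tS_t$ is infinite with positive probability. Hence $p_c\le p'$. Since $p'>1/2$ was arbitrary, $p_c\le1/2$. ∎

## 7. Proof of Theorem 3

We build long cycles that are open with probability bounded below at some density $q<1/2$. The networks are variants of the diamond hierarchical lattice, and the recursion is in the spirit of Moore and Shannon's reliable circuits.

### 7.1 Construction

Fix integers $b,r\ge2$. Let $\Lambda$ be the piece of the triangular lattice on
$$\{0,\dots,b\}\times\{1,\dots,r(b+1)\},$$
with edges in directions $(1,0)$, $(0,1)$ and $(1,1)$. It contains $r$ disjoint rhombi of $(b+1)^2$ vertices each. It has at most $M=3r(b+1)^2$ edges.

Define plane graphs $X_n$, each with two terminals. Let $X_0$ be a single edge. To obtain $X_{n+1}$:

1. Replace each edge of $\Lambda$ by a copy of $X_n$, whose terminals are the endpoints of that edge.
2. Add two new terminals. Join one by ordinary edges to all vertices in the left column of $\Lambda$, and the other to all vertices in the right column.

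All degrees are at most $6r(b+1)+1$. The terminals of $X_n$ are at distance at least $b^n$. For $n\ge1$, the graph $X_n$ occupies a disc bounded by two paths between its terminals. Their common length satisfies $\ell_{n+1}=b\ell_n+2$ with $\ell_0=1$, so $\ell_n\le3b^n$.

Fix an edge of $\Lambda$ with both endpoints in the interior, and regard $X_n$ as the copy on that edge in $X_{n+1}$. Each disc lies in the interior of the next. So $X=\bigcup_nX_n$ can be drawn with these discs exhausting the plane, and every face of $X$ is bounded by a cycle.

Fill each face of $X$, with boundary $u_1,\dots,u_L$, as follows. Place inside it a triangle of side $L$ from the triangular lattice, with boundary $v_1,\dots,v_{3L}$. Join $u_i$ to $v_{3i},\dots,v_{3i+3}$, with indices modulo $3L$. The result is a plane triangulation $G$ of bounded degree.

With unit equilateral triangles, a filled face is bi-Lipschitz equivalent to a Euclidean disc of radius $L$, uniformly in $L$. So within a filled face:

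- a cycle of length $m$ encloses $O(m^2)$ triangles;
- two boundary vertices joined by a path of length $m$ are joined by a boundary arc of length $O(m)$.

### 7.2 Isoperimetry

Put $\alpha=\log M/\log b$, which exceeds 2. As in [FG], we derive expansion from a bound on the area inside cycles. Constants may depend on $b$ and $r$.

Let $T_n$ be the number of triangles of $G$ inside a copy of $X_n$. Then $T_{n+1}\le MT_n+O(b^{2n})$. Since $M>b^2$, this gives $T_n=O(M^n)$.

Consider a cycle of $X$ of length $\ell$, and take a smallest copy of some $X_n$ containing it. The ordinary edges at the two terminals form a forest, and the subcopies attach only at their terminals. So the cycle crosses some copy of $X_{n-1}$ from one terminal to the other. Hence $\ell\ge b^{n-1}$, and the cycle encloses at most $T_n=O(\ell^\alpha)$ triangles.

Now consider a cycle of $G$ of length $\ell$. If it lies in one filled face, it encloses $O(\ell^2)$ triangles. Otherwise, replace each excursion into a filled face by the shorter boundary arc with the same endpoints. Modulo 2, this changes the cycle by the boundaries of $O(\ell^2)$ triangles. What remains is a sum of cycles of $X$ of total length $O(\ell)$. So the original cycle encloses $O(\ell^\alpha)$ triangles.

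A finite connected set $A$ is surrounded by a cycle in $\partial A$, so $|A|=O(|\partial A|^\alpha)$. The same bound follows for every finite $A$ by summing over its components, since degrees are bounded. Therefore
$$\operatorname{Dim}(G)\ge\frac{\alpha}{\alpha-1}>1.\tag{11}$$

### 7.3 Percolation

Say that $X_n$ is *crossed* if it contains a path between its terminals whose interior vertices are all $q$-open. Let $a_n$ be the probability of this event, so that $a_0=1$.

We claim that if $\inf_na_n>0$, then $p_c(G)\ge1-q$. In $X_{n+1}$, consider the event that all vertices on the boundary cycle of $\Lambda$ are $q$-open and all copies of $X_n$ along that cycle are crossed. These events have probability bounded below, and they use disjoint sets of vertices for different $n$. Each produces a $q$-open cycle surrounding $X_n$. So almost surely every vertex is surrounded by a $q$-open cycle. The remaining vertices form a percolation of density $1-q$ with no infinite cluster, which proves the claim.

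**First assertion.** Put
$$\eta=\frac1{16(b+1)^2},\qquad q=\frac12-\eta,$$
and choose $r=O(\log b)$ with $(3/4)^r\le\eta$. Suppose that $a_n\ge1-\eta$.

By the Hex theorem and symmetry, a rhombus is crossed from left to right with probability exactly $1/2$ at site density $1/2$. Now lower the density to $q$, and delete the edges whose copies of $X_n$ are not crossed. A rhombus has $(b+1)^2$ vertices and at most $3(b+1)^2$ edges, so the crossing probability falls by at most $4(b+1)^2\eta=1/4$. The $r$ rhombi are independent, so
$$a_{n+1}\ge1-(3/4)^r\ge1-\eta.$$
By induction and the claim, $p_c\ge1/2+\eta$. As $b\to\infty$ we have $\alpha\to2$, so the bound (11) tends to 2.

**Second assertion.** Fix any $q\in(0,1)$. Take $b=2$, and choose $r$ with $(1-q^3/4)^r\le1/2$. If $a_n\ge1/2$, each horizontal row of $\Lambda$ independently gives a crossing with probability at least $q^3/4$. Hence $a_{n+1}\ge1/2$. So $p_c\ge1-q$, while $\operatorname{Dim}(G)>1$ by (11). ∎
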